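\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cD}{{\cal D}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{$L^2$-type Lyapunov functions for multi-dimensional shock waves in potential flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an $L^2$-type Lyapunov function around every planar shock of potential gas dynamics, in any space dimension. It yields uniqueness and global-in-time stability among flows that may contain infinitely many other shocks. Behind the front the perturbation may be large, provided it satisfies an explicit subsonic condition. We also prove a weak-strong stability theorem for curved shocks of general variational wave equations.
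\end{abstract}

\paragraph{AMS classification}: 35L65, 35L67, 35B35, 76L05.

\paragraph{Key words}: Systems of conservation laws, Lyapunov functions, relative entropy, multi-dimensional shocks.

\paragraph{Notations.} We write $x=(x_1,x')\in\R^d$, and $e_1$ is the first basis vector. The index $0$ refers to time. The operators $D$ and $\Div$ act on $(t,x)$, while $\nabla$ and $\dv$ act on $x$. For a smooth function $\eta$, we set $\eta(u|\bar u)=\eta(u)-\eta(\bar u)-{\rm d}\eta(\bar u)\cdot(u-\bar u)$. The $L^p$-norm is $\|\cdot\|_p$. The constant $C>0$ may change from line to line.

\section{Introduction}

This paper deals with the $L^2$-stability of shock waves for systems of conservation laws in several space dimensions. Our main example is the system of potential flow,
\begin{equation}\label{eq:pot}
\partial_t\rho+\dv(\rho v)=0,\qquad \partial_tv+\nabla\Big(\frac{|v|^2}2+i(\rho)\Big)=0,\qquad {\rm curl}\,v=0,
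\end{equation}
a standard model for multi-dimensional shocks \cite{MT,CF}. The unknown is $u=(\rho,v)$. The enthalpy $i$, the pressure $p$ and the sound speed $c$ are related by $p'=\rho i'=c^2$. We assume that
\begin{equation}\label{eq:hyp}
c\hbox{ is smooth, positive, non-decreasing and concave over }(0,+\infty).
\end{equation}
This covers $p=\rho^\gamma$ for $1\le\gamma\le3$.

When $d\ge2$, $BV$-estimates fail for most systems (J. Rauch \cite{Rau}), and one has to work in $L^2$. The relative entropy method of C. Dafermos \cite{Daf} and R. J. DiPerna \cite{DiP} shows that Lipschitz solutions are $L^2$-stable among entropy solutions. In one space dimension, the method also applies to shocks. DiPerna proved their uniqueness within the class $BV$. N. Leger and A. Vasseur \cite{Leg,LV} obtained $L^2$-stability up to a shift, among solutions having strong traces. M.-J. Kang and A. Vasseur \cite{KV} turned this into a contraction by giving different weights to the two sides of the shock, and the theory now reaches small $BV$ solutions \cite{CKV}.

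D. Serre \cite{Ser} names multi-dimensional systems as the final aim of this line of research. He observes that Leger's theorem has no direct multi-dimensional counterpart, even for a scalar equation, and he constructs other $L^2$-type Lyapunov functions in the scalar case. Little is known for systems. The stability theorems of A. Majda \cite{Maj}, and of A. Majda and E. Thomann \cite{MT} for (\ref{eq:pot}), are local in time. They compare piecewise smooth solutions, so that they cease to apply when a second shock forms. For the isentropic Euler system, planar rarefaction waves are unique among bounded entropy solutions \cite{FK}, but planar shocks are not \cite{CDK,MK}. The recent works \cite{CCVW1,CCVW2} treat planar shocks within vanishing viscosity limits, for suitable classes of data.

We prove below that a multi-dimensional shock of (\ref{eq:pot}) does have a Lyapunov function. To our knowledge, this is the first $L^2$-stability theorem for a shock of a multi-dimensional system in which the competitors are inviscid solutions with an arbitrary set of further discontinuities.

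\bigskip

By a {\em flow} we mean a bounded weak solution $u\in C([0,T);L^1_{\rm loc})$ of (\ref{eq:pot}), with density bounded away from zero; here $T\le+\infty$. A discontinuity is always crossed by the gas (Paragraph \ref{ss:curve}). The side from which the gas comes is {\em ahead} (index $a$), the other one is {\em behind} (index $b$), and $[f]=f_b-f_a$. If $n$ is the unit normal pointing ahead and $\sigma$ is the normal speed, we set $\nu=(\sigma,-n)$. The jump is {\em compressive} if $\rho_b>\rho_a$.

For $w\in\R^d$, the energy measured by an observer of velocity $w$, and its flux, are
$$\eta_w(u)=\frac12\rho|v-w|^2+\rho i(\rho)-p(\rho),\qquad q_w(u)=\eta_w(u)v+p(\rho)(v-w).$$
Each pair $(\eta_w,q_w)$ is an entropy pair of (\ref{eq:pot}). Since $\rho v$ is not one of the conserved variables, different observers have different relative entropies. The Hessian of $\eta_w$ with respect to $(\rho,v)$ is
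$$\begin{pmatrix}c^2/\rho&(v-w)^T\\ v-w&\rho I_d\end{pmatrix}.$$
It is positive definite exactly when $|v-w|<c(\rho)$. Such a state is called {\em $w$-subsonic}.

We consider flows with values in the union of two compact sets $K_a$ and $K_b$, the densities in $K_b$ being larger than those in $K_a$. Let $\chi$ be the characteristic function of $\{u\in K_b\}$. The flow is {\em admissible} if it satisfies either of the following conditions.
\begin{itemize}
\item[(BV)] $u\in BV_{\rm loc}((0,T)\times\R^d)$, and its jumps are compressive.
\item[(ST)] Up to a null set, $\{\chi=1\}$ is an open set with locally Lipschitz boundary $\Sigma$ in $(0,T)\times\R^d$. The flow has strong traces\footnote{If $\Sigma$ is locally the graph $z=k(z')$, this means $\varepsilon^{-1}\int_0^\varepsilon\!\int|u(z',k(z')\pm z)-u_\pm(z')|\,dz'dz\to0$ for some functions $u_\pm$.} on both sides of $\Sigma$, and they form a compressive jump. The inequality $\partial_t\eta_w(u)+\dv q_w(u)\le0$ holds in every open set, disjoint from $\Sigma$, on which the essential range of $u$ is $w$-subsonic.
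\end{itemize}
The first class is the analogue of DiPerna's; no bound on the total variation will be used. The second one is the analogue of that of Leger and Vasseur, and requires no regularity away from $\Sigma$. In both cases the {\em front} $\Sigma$ is the jump set of $\chi$, and $D\chi=\nu\,dS$, where $dS$ is the surface measure on $\Sigma$ divided by $|\nu|$.

Let $\bar u$ be a planar compressive shock. After a change of frame and of the unit of density,
$$\bar u(t,x)=\left\{\begin{array}{ll}\bar u_a=(1,0)&\hbox{if }x_1>\bar st,\\ \bar u_b=(\bar\rho,\bar me_1)&\hbox{if }x_1<\bar st.\end{array}\right.$$
We set $\bar\nu=(\bar s,-e_1)$ and
\begin{equation}\label{eq:w}
\bar w=\frac{(\bar\rho-1)\,\bar s^2\bar m}{\bar\rho\,\bar s\,\bar m-p(\bar\rho)+p(1)}\,,\qquad {\cal U}=\{(\rho,v)\,;\ \rho>1,\ |v-\bar we_1|<c(\rho)\}.
\end{equation}

\begin{thm}[Planar shocks.]\label{th:plan}
Assume (\ref{eq:hyp}). The dimension and the strength of the shock are arbitrary. Then $\cal U$ is a convex open neighbourhood of $\bar u_b$.

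Let $K_b\subset{\cal U}$ be any compact set containing $\bar u_b$. There exist a closed ball $K_a$ centered at $\bar u_a$, of positive radius, and constants $A,C>0$, with the following property. Define
$$H(u)=\left\{\begin{array}{ll}\eta_{\bar we_1}(u|\bar u_b)&\hbox{if }u\in K_b,\\ A\,\eta_0(u|\bar u_a)&\hbox{if }u\in K_a.\end{array}\right.$$
Then every admissible flow with values in $K_a\cup K_b$ satisfies, for $0\le t_1<t_2<T$,
\begin{multline}\label{eq:lyap}
\int H(u(t_2))\,dx+\frac1C\int_{\Sigma\cap\{t_1<t<t_2\}}\left(|u_a-\bar u_a|^2+|u_b-\bar u_b|^2+|\nu-\bar\nu|^2\right)dS\\ \le\int H(u(t_1))\,dx.
\end{multline}
In particular, if $u(0)=\bar u(0)$, then $u\equiv\bar u$.
\end{thm}

The function $H(u)$ is comparable to the squared distance from $u$ to $\{\bar u_a,\bar u_b\}$. Our Lyapunov function is therefore equivalent to the squared $L^2$-distance from $u(t)$ to the target set of functions taking only these two values. The front need not be a graph, nor be connected, and its normal need not be close to $e_1$. The set $\cal U$ is unbounded. For instance, if $c(\rho)=\rho$ and $\bar u_b=(2,e_1)$, it is given by $\rho>1$ and $|v-\frac{12}5e_1|<\rho$.

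The theorem holds, with the same proof, when the space domain is $\R\times\T^{d-1}$. It then gives orbital stability in Leger's sense, and shows that the front becomes flat.

\begin{cor}\label{c:per}
Let $u$ be as in Theorem \ref{th:plan}, over $\R\times\T^{d-1}$, with $\varepsilon:=\|u(0)-\bar u(0)\|_2$ finite. If $\varepsilon$ is small enough, then
$$\sup_{0\le t<T}\ \inf_{h\in\R}\|u(t)-\bar u(0,\cdot-he_1)\|_2\le C\sqrt\varepsilon\,,$$
where $C$ and the smallness condition do not depend on $u$ or $T$. If $T=+\infty$, then whatever the value of $\varepsilon$,
$$\lim_{t\to+\infty}\ \inf_{h\in\R}\|\chi(t)-{\bf 1}_{\{x_1<h\}}\|_1=0.$$
\end{cor}

\bigskip

Our second result concerns curved shocks. It holds for every hyperbolic Euler--Lagrange equation
\begin{equation}\label{eq:EL}
\Div J(D\varphi)=0,\qquad J={\rm d}L,
\end{equation}
where $\varphi$ is scalar. The Lagrangian $L$ is smooth over an open set ${\cal O}\subset\R^{1+d}$. Its Hessian $g_P$ has signature $(+,-,\ldots,-)$, and $g_P^{00}>0$. A covector $\xi$ is {\em timelike} at $P$ if $g_P(\xi,\xi)>0$ and $(g_P\xi)^0>0$. The vector $g_P\xi$ is then called timelike too; thus timelike always means future-directed. The energy current associated with a vector $X$ is
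$$E_X(P)=(X\cdot P)J(P)-L(P)X.$$
System (\ref{eq:pot}) is of this form (Paragraph \ref{ss:cur}).

A jump $(P_a,P_b,\nu)$ of (\ref{eq:EL}), where the conormal $\nu$ points from side $a$ to side $b$, obeys the Rankine--Hugoniot relations
\begin{equation}\label{eq:RH}
[P]=\kappa\nu\quad(\kappa\ne0),\qquad\nu\cdot[J]=0.
\end{equation}
We call it a {\em stable shock} if
\begin{equation}\label{eq:stab}
\nu\hbox{ is timelike at }P_a,\qquad V:=[J]/\kappa\hbox{ is timelike at }P_b.
\end{equation}
This is a condition of the type met in the linearized theory \cite{Gar,MT}. Every compressive shock of (\ref{eq:pot}) satisfies it.

The reference solution lives on $[0,T]\times\R^d$. It has a front $x_1=\bar h(t,x')$ with $D\bar h\in W^{1,\infty}$, and we set $y=x_1-\bar h(t,x')$. Its gradient is $\bar P_a$ for $y>0$ and $\bar P_b$ for $y<0$. We assume that, for some $\delta_0>0$, these fields extend to $\{y>-\delta_0\}$ and $\{y<\delta_0\}$ respectively, as gradients of class $W^{2,\infty}$ with values in a compact subset of $\cal O$. The extensions need not solve (\ref{eq:EL}).

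The competitor is a {\em solution with a front}. This is a weak solution $\varphi$, whose gradient belongs to $C([0,T];L^1_{\rm loc})$ and takes values in a compact subset of $\cal O$, together with a Lipschitz function $h(t,x')$. We ask that $D\varphi$ have strong traces on both sides of $\Sigma=\{x_1=h\}$, and that
\begin{equation}\label{eq:ent}
\Div E_X(D\varphi)\le0
\end{equation}
in every open set disjoint from $\Sigma$, for every constant $X$ that is timelike on the essential range of $D\varphi$ over this set.

\begin{thm}[Curved shocks.]\label{th:curv}
Assume that along $\{y=0\}$, the triples $(\bar P_a,\bar P_b,-Dy)$ remain in a compact set of stable shocks. Then there exist $\delta,C>0$ with the following property. Let $(\varphi,h)$ be a solution with a front, such that $\|h-\bar h\|_\infty\le\delta$. Define $Z=D\varphi-\bar P_a$ for $x_1>h$ and $Z=D\varphi-\bar P_b$ for $x_1<h$. If $\|Z\|_\infty\le\delta$, then
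$$\|Z(t)\|_2^2+\|(h-\bar h)(t)\|_2^2\le Ce^{Ct}\left(\|Z(0)\|_2^2+\|(h-\bar h)(0)\|_2^2\right).$$
\end{thm}

For flows of class (BV), the existence of the Lipschitz front is automatic (Proposition \ref{p:gas}). Thus the piecewise smooth shocks of potential flow are unique among nearby $BV$ flows with compressive jumps.

\bigskip

Let us comment on the scope of these statements and on the origin of the method.
\begin{itemize}
\item The restriction on the range of the competitor is an assumption. We do not prove that it is propagated, and we do not know whether it can be removed. We do not address existence.
\item A hypothesis on traces is present in the one-dimensional theory too. It is automatic for genuinely nonlinear $2\times2$ systems when all the entropy inequalities hold \cite{Tal}, while a single entropy inequality allows for non-uniqueness \cite{Kru}.
\item Multipliers transversal to the boundary are classical for smooth solutions of the oblique derivative problem \cite{Gar,MT}, and Lemma \ref{l:mult} is a form of this idea. The weight $A$ is borrowed from \cite{KV}. Computing the production at the front along the shock curve follows \cite{DiP,LV}. We add two observations. The multiplier defines an exact nonlinear entropy, which all the secondary shocks dissipate although the main one does not. And the value (\ref{eq:w}) controls the front for {\em all} strengths and orientations.
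\item Flows with vorticity are not covered. For the Euler system, the functions $\eta_w$ differ by linear functions of the conserved variables, so that there is no observer to choose.
\end{itemize}

\paragraph{Outline of the paper.} Section \ref{s:main} introduces the relative energy currents, studies the shock curve, and computes the production along the front when the gas ahead is undisturbed. Theorem \ref{th:plan} and Corollary \ref{c:per} are proved in Section \ref{s:plan}, and Theorem \ref{th:curv} in Section \ref{s:curv}.

\section{Main results towards Theorem \protect\ref{th:plan}}\label{s:main}

\subsection{Relative energy currents}\label{ss:cur}

We identify a state $u=(\rho,v)$ with the covector $P=(-i(\rho)-\frac12|v|^2,v)$. The last two equations of (\ref{eq:pot}) say that $P=D\varphi$. With $L(P):=p(\rho)$, we find
$$J=-(\rho,\rho v),\qquad g_P(\xi,\xi)=\frac\rho{c^2}(\xi_0+v\cdot\vec\xi\,)^2-\rho|\vec\xi\,|^2\quad\hbox{for }\xi=(\xi_0,\vec\xi\,).$$
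Hence the first equation is (\ref{eq:EL}). The vector $X=(1,w)$ is timelike if and only if the state is $w$-subsonic, and $E_X=(\eta_w,q_w)+\frac12|w|^2J$.

We now return to a general Lagrangian. Given a vector $X$ and a state $\bar P$, write $Z=P-\bar P$ and $\bar J=J(\bar P)$. The {\em relative current} is
\begin{align}
Q_{X,\bar P}(P)&=(X\cdot Z)(J(P)-\bar J)-L(P|\bar P)X\label{eq:Q}\\
&=E_X(P)-(X\cdot\bar P)J(P)+\left((\bar J\cdot Z)X-(X\cdot Z)\bar J\right)+L(\bar P)X.\label{eq:Qdec}
\end{align}
For (\ref{eq:pot}) and $X=(1,w)$, (\ref{eq:Qdec}) shows that its time component differs from $\eta_w$ by an affine function of $(\rho,v)$. Since it vanishes to second order at $\bar P$, it is the relative entropy of $\eta_w$. Taylor's formula gives, for a covector $\xi$,
\begin{equation}\label{eq:B}
\begin{gathered}
Q_{X,\bar P}(P)\cdot\xi=B_{\bar P}(X,\xi;Z)+O(|Z|^3),\\ B_{\bar P}(X,\xi;Z):=(X\cdot Z)g_{\bar P}(\xi,Z)-\tfrac12(X\cdot\xi)g_{\bar P}(Z,Z).
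\end{gathered}
\end{equation}

\begin{prop}\label{p:cur}
\begin{enumerate}
\item If $X$ and $\xi$ are timelike at $\bar P$, the form $B_{\bar P}(X,\xi;\cdot)$ is positive definite.
\item Across a jump satisfying (\ref{eq:RH}), one has
\begin{equation}\label{eq:jump}
[Q_{X,\bar P}]\cdot\nu=[E_X]\cdot\nu=-(X\cdot\nu)\,\cD,\qquad\cD:=L(P_b|P_a)=-L(P_a|P_b).
\end{equation}
\item Let $P=D\varphi\in BV_{\rm loc}$ solve (\ref{eq:EL}), with values in a compact set $K$. Let $Q$ be a smooth map that coincides, near each point of $K$, with some $Q_{X,\bar P}$ or $E_X$. Then the measure $\Div Q(P)$ is carried by the jump set of $P$, where it equals $[Q]\cdot\nu\,dS$.
\end{enumerate}
\end{prop}

\bepr
1. In a suitable basis, $g_{\bar P}={\rm diag}(1,-I_d)$ and $\xi=(1,0)$. Then $B=\frac12X^0|Z|^2+Z_0\,\vec X\cdot\vec Z$, with $X^0>|\vec X|$.

2. By (\ref{eq:RH}), $J_a\cdot[P]=J_b\cdot[P]$, so that both expressions of $\cD$ agree. Next,
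$$[E_X]\cdot\nu=\kappa(X\cdot\nu)(J_a\cdot\nu)-[L](X\cdot\nu)=-(X\cdot\nu)\cD.$$
The other terms of (\ref{eq:Qdec}) have continuous normal components.

3. We use Vol'pert's chain rule (\cite{AFP}, Theorem 3.96). For a $C^1$ map $F$, the diffuse part of $D(F\circ P)$ is ${\rm d}F(\tilde P)\tilde DP$, where $\tilde P\in K$ is the approximate limit of $P$ and $\tilde DP$ is the diffuse part of $DP$. The jump part is $[F]\otimes\nu\,dS$. Here $\tilde DP$ is symmetric, and (\ref{eq:EL}) gives $g_{\tilde P}:\tilde DP=0$. Now
$$\frac{\partial Q_{X,\bar P}^\alpha}{\partial P_\beta}=(X\cdot Z)g_P^{\alpha\beta}+X^\beta(J-\bar J)^\alpha-X^\alpha(J-\bar J)^\beta$$
is the sum of a multiple of $g_P$ and of a skew-symmetric matrix. The same is true for $E_X$. Therefore the diffuse part of $\Div Q(P)$ vanishes.
\enpr

\subsection{The shock curve and the choice of the observer}\label{ss:curve}

Consider a jump of (\ref{eq:pot}). The spatial part of $\nu$ is not zero, for otherwise (\ref{eq:RH}) would give $[v]=0$ and $[\rho]=0$. Write $\nu=(\sigma,-n)$ with $|n|=1$, and $r=\sigma-v\cdot n$. Then (\ref{eq:RH}) reads
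\begin{equation}\label{eq:RHgas}
[v]=mn,\qquad m=r_a-r_b=-\kappa,\qquad[\rho r]=0,\qquad\Big[i+\frac{r^2}2\Big]=0.
\end{equation}
If $\rho r=0$, there is no jump. We may therefore orient $n$ so that $r_a,r_b>0$, which is the convention of the introduction. The numbers $r_a,r_b$ are smooth functions of $\rho_a\ne\rho_b$, and
$$\cD=[p]-\rho_ar_am.$$

To study compressive shocks, we may assume $u_a=(1,0)$ and $i(1)=0$, since (\ref{eq:hyp}) is unaffected by a change of the unit of density. Write $\rho>1$, $r$, $c$ for the values behind, and $s=\sigma=r_a$. Then
\begin{equation}\label{eq:hug}
s=\rho r,\qquad m=(\rho-1)r,\qquad r^2=\frac{2i(\rho)}{\rho^2-1}=\frac{\int_1^\rho(c(z)/z)^2z\,dz}{\int_1^\rho z\,dz}\,.
\end{equation}
By (\ref{eq:hyp}), $c(z)/z$ is non-increasing. Hence $r$ is a non-increasing function of $\rho$, and $r\le c(1)\le c$. Equality cannot hold in both places, because $c(z)$ and $c(z)/z$ are not both constant. Therefore
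$$\Delta:=c^2-r^2$$
is positive and non-decreasing. Differentiating $s^2=r^2+2i$, $s=\rho r$ and $\cD=p(\rho)-p(1)-sm$, we get
\begin{equation}\label{eq:diff}
s\frac{ds}{d\rho}=\frac{\rho\Delta}{\rho^2-1}\,,\qquad M:=\frac{d\cD}{ds}=(\rho-1)m,\qquad\frac{d\cD}{d\rho}=\frac{\rho-1}{\rho+1}\,\Delta.
\end{equation}
Thus $s$ increases from $c(1)$, and can be used as a parameter, while $\cD$ increases from $0$. In particular, every compressive shock satisfies
\begin{equation}\label{eq:lax}
r_a>c(\rho_a),\qquad r_b<c(\rho_b),\qquad\cD>0.
\end{equation}

Let us define
$$\theta=\frac\cD{sM}\,,\qquad W(s)=\frac s{1-\theta}=\frac{s^2M}{sM-\cD}\,,$$
so that (\ref{eq:w}) reads $\bar w=W(\bar s)$.

\begin{lemma}\label{l:W}
Along the curve of compressive shocks, one has $0<\theta<\frac13$ and
$$W'>0,\qquad s<W<m+c.$$
\end{lemma}

\bepr
The ratio $M/s^2=(1-1/\rho)^2/r$ is increasing. Hence
$$\cD=\int_{c(1)}^sM(s')\,ds'<\frac M{s^2}\cdot\frac{s^3}3\,,$$
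that is $\theta<\frac13$. In particular $W>s$.

Next, we have
$$\frac d{d\rho}\,\frac{\rho(\rho-1)^2}{(\rho+1)^2}=\frac{\rho-1}{\rho+1}\left(1+\frac{2(\rho-1)}{(\rho+1)^2}\right)\ge\frac{\rho-1}{\rho+1}\,.$$
Since $\Delta$ is non-decreasing, (\ref{eq:diff}) yields $\cD\le\Delta\rho(\rho-1)^2/(\rho+1)^2$. Because $sM=\rho r^2(\rho-1)^2$, this is
\begin{equation}\label{eq:theta}
\theta(\rho+1)^2r^2\le\Delta.
\end{equation}

From $s^2M=s^3(\rho-1)^2/\rho$ and (\ref{eq:diff}), we obtain
$$s\frac d{ds}\log(s^2M)=3+\frac{(\rho+1)^2r^2}\Delta\,.$$
Differentiating $1/W=1/s-\cD/(s^2M)$, we infer
$$s^2\frac d{ds}\frac1W=-2+3\theta+\frac{\theta(\rho+1)^2r^2}\Delta<0.$$

Finally, $W-m=r\left(1+\frac{\rho\theta}{1-\theta}\right)$. Using $\theta<\frac13$, the identity $(\rho+1)^2-3\rho-\frac34\rho^2=(\frac\rho2-1)^2$, and (\ref{eq:theta}), we find
$$(W-m)^2-r^2=\theta r^2\left(\frac{2\rho}{1-\theta}+\frac{\theta\rho^2}{(1-\theta)^2}\right)<\theta r^2\Big(3\rho+\frac34\rho^2\Big)\le\Delta.$$
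This is $W-m<c$.
\enpr

Thus our observer is faster than the shock, but subsonic with respect to the gas behind it. In particular $\bar u_b\in\cal U$. The set $\cal U$ is convex because $c$ is concave. This proves the first assertion of Theorem \ref{th:plan}.

\subsection{The production along the front}\label{ss:prod}

Let $Q_b$ be the relative current with $X=(1,\bar we_1)$ and reference state $\bar u_b$. Define
$$\Gamma(s)=\Big(\frac{\bar w}s-1\Big)\cD(s).$$

\begin{prop}\label{p:key}
Let $u_b$ be the state behind an arbitrary compressive shock, of speed $s$ and direction $n$, which moves into the state $\bar u_a$. Then
\begin{equation}\label{eq:key}
Q_b(u_b)\cdot\nu=-s\left(\Gamma(\bar s)-\Gamma(s)\right)-\frac{\bar w}2\,\cD(s)\,|n-e_1|^2.
\end{equation}
The function $\Gamma$ has a strict global maximum at $\bar s$, and $\Gamma''(\bar s)<0$.
\end{prop}

\bepr
Let us first take $X=(1,we_1)$ with an arbitrary $w$, and denote $Q$ the current relative to $\bar u_b$. We evaluate (\ref{eq:Q}) at $\bar u_a$. We have
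$$\bar P_a-\bar P_b=\bar m(\bar s,-e_1),\qquad J(\bar P_a)-J(\bar P_b)=(\bar\rho-1)(1,\bar se_1),$$
and $L(\bar P_a|\bar P_b)=-\cD(\bar s)$. Hence
$$Q(\bar u_a)=\cD(\bar s)(1,we_1)-(w-\bar s)M(\bar s)(1,\bar se_1).$$
On the other hand, (\ref{eq:jump}) gives
\begin{equation}\label{eq:anyw}
Q(u_b)\cdot\nu=Q(\bar u_a)\cdot(s,-n)-(s-wn_1)\cD(s).
\end{equation}
The choice $w=\bar w$ means that $w\cD(\bar s)=(w-\bar s)\bar sM(\bar s)$. It cancels the spatial part of $Q(\bar u_a)$, and leaves $Q_b(\bar u_a)=(-\Gamma(\bar s),0)$. Since $1-n_1=\frac12|n-e_1|^2$, (\ref{eq:anyw}) becomes (\ref{eq:key}).

The last assertion follows from Lemma \ref{l:W} and from the formula
$$\Gamma'(s)=M(s)\Big(\frac{W(\bar s)}{W(s)}-1\Big).$$
\enpr

\paragraph{Remark.} For $s=\bar s$, the right-hand side of (\ref{eq:anyw}) equals $(\bar s-w)\bar sM(\bar s)(1-n_1)$. The usual relative energy of gas dynamics corresponds to $w=\bar m<\bar s$. A tilted shock of speed $\bar s$ therefore {\em produces} this relative energy, whatever weight is put ahead. This is why the one-dimensional functional has to be modified.

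\section{Proof of Theorem \protect\ref{th:plan}}\label{s:plan}

Let $Q_a$ be the relative current with $X=(1,0)$ and reference state $\bar u_a$. Define $Q=Q_b$ near $K_b$ and $Q=AQ_a$ near $K_a$, so that $Q^0=H$. We shall prove that $\Div Q(u)\le0$, with a strict dissipation along the front.

\subsection{Perturbation of the state ahead}

The densities in $K_b$ belong to an interval $[\rho_1,\rho_2]$ with $\rho_1>1$. We take the radius $\delta$ of $K_a$ less than $(\rho_1-1)/2$, and so small that the states of $K_a$ are $0$-subsonic.

\begin{lemma}\label{l:front}
If $\delta$ is small and $A$ is large, then every compressive shock with $u_a\in K_a$ and $u_b\in K_b$ satisfies
$$[Q]\cdot\nu\le-\frac1C\left(|u_a-\bar u_a|^2+|u_b-\bar u_b|^2+|\nu-\bar\nu|^2\right).$$
\end{lemma}

\bepr
By (\ref{eq:RHgas}), $u_b$ and $\nu$ are smooth functions of $(u_a,\rho_b,n)$ over the compact set $K_a\times[\rho_1,\rho_2]\times S^{d-1}$. Set
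$$\alpha=|u_a-\bar u_a|,\qquad\beta=|\rho_b-\bar\rho|+|n-e_1|.$$
Then $|u_b-\bar u_b|+|\nu-\bar\nu|\le C(\alpha+\beta)$.

Consider $\Psi(u_a,\rho_b,n):=Q_b(u_b)\cdot\nu$. Proposition \ref{p:key} gives $\Psi(\bar u_a,\rho_b,n)\le-\beta^2/C$ over $[\rho_1,\rho_2]\times S^{d-1}$. Because $Q_b$ vanishes to second order at $\bar u_b$, we have $|\partial\Psi/\partial u_a|\le C(\alpha+\beta)$. Hence $\Psi\le-\beta^2/C+C\alpha(\alpha+\beta)$, and by Young's inequality
$$Q_b(u_b)\cdot\nu\le-\frac{\beta^2}C+C\alpha^2.$$

When $u_a=\bar u_a$, the covectors $\nu$ form a compact set, and by (\ref{eq:lax}) they are timelike at $\bar u_a$. By (\ref{eq:B}) and the first part of Proposition \ref{p:cur}, we obtain $Q_a(u_a)\cdot\nu\ge\alpha^2/C$ for $\delta$ small. Since $[Q]=Q_b(u_b)-AQ_a(u_a)$, it remains to choose $A$ large.
\enpr

\subsection{Two facts about divergence inequalities}

\begin{lemma}\label{l:div}
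Let $F$ be a bounded vector field over $(0,T)\times\R^d$.
\begin{enumerate}
\item Assume that $F$ has strong traces on both sides of a Lipschitz hypersurface $\Sigma$, and that $\Div F\le f$ away from $\Sigma$, with $f$ bounded. Then $\Div F\le f+[F]\cdot\nu\,dS$.
\item Assume that $F^0\in C([0,T);L^1_{\rm loc})$, $|F|\le CF^0$ and $\Div F+\mu\le\lambda F^0$, where $\mu$ is a non-negative measure and $\lambda\ge0$. Then
$$\int F^0(t_2)\,dx+\mu(\{t_1<t<t_2\})\le e^{\lambda(t_2-t_1)}\int F^0(t_1)\,dx.$$
\end{enumerate}
\end{lemma}

\bepr
1. Where $\Sigma$ is the graph $z=k(z')$, multiply the test function by $\min\{1,|z-k(z')|/\varepsilon\}$ and let $\varepsilon\to0$.

2. Over $(t_1,t_2)$, use the test function $e^{-\lambda t}\omega(|x|+Ct-R)$, where $\omega$ is non-increasing, equal to $1$ on $\R^-$ and to $0$ on $(1,+\infty)$. The term containing $\omega'$ has the favourable sign. Then let $R\to+\infty$.
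\enpr

\subsection{End of the proof}

The convex hull of $K_b$ is a compact subset of $\cal U$, on which $\eta_{\bar we_1}$ is uniformly convex. Likewise, $\eta_0$ is uniformly convex over $K_a$. Thus $H(u)$ is comparable to $|u-\bar u_b|^2$ over $K_b$, and to $|u-\bar u_a|^2$ over $K_a$. In particular $|Q|\le CQ^0$.

We claim that
\begin{equation}\label{eq:master}
\Div Q(u)\le[Q]\cdot\nu\,dS|_\Sigma\,.
\end{equation}

In the case (ST), the energy inequality holds with $w=\bar we_1$ behind the front, and with $w=0$ ahead. The other terms of (\ref{eq:Qdec}) are divergence-free, because $\Div J=0$ and $P$ is a gradient. Hence $\Div Q(u)\le0$ away from $\Sigma$, and the first part of Lemma \ref{l:div} applies.

In the case (BV), Proposition \ref{p:cur} tells us that $\Div Q(u)$ is carried by the jumps. Away from $\Sigma$, the two states of a jump belong to the same set $K_b$ or $K_a$. They are $w$-subsonic for the corresponding observer, $w=\bar we_1$ or $w=0$. By (\ref{eq:lax}),
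\begin{equation}\label{eq:sec}
(1,w)\cdot\nu=r_a+(v_a-w)\cdot n>c(\rho_a)-|v_a-w|>0.
\end{equation}
Since $\cD>0$, (\ref{eq:jump}) shows that such a jump contributes a negative amount. This proves (\ref{eq:master}).

Inequality (\ref{eq:lyap}) now follows from (\ref{eq:master}), Lemma \ref{l:front} and the second part of Lemma \ref{l:div}.

If $u(0)=\bar u(0)$, then (\ref{eq:lyap}) gives $u=\chi\bar u_b+(1-\chi)\bar u_a$, and $\nu=\bar\nu$ along $\Sigma$. Hence $(\partial_t+\bar s\partial_1)\chi=(\sigma-\bar sn_1)\,dS=0$, and $u\equiv\bar u$. Theorem \ref{th:plan} is proved.
\enpr

\subsection{Proof of Corollary \protect\ref{c:per}}

We take a torus of unit volume and work in the variables $(t,y,x')$, where $y=x_1-\bar st$. Then
$$\partial_t\chi=(\sigma-\bar sn_1)\,dS,\qquad\partial_y\chi=-n_1\,dS,\qquad\nabla'\chi=-n'\,dS.$$
Given $t>0$, let $I=(\max\{0,t-1\},t)$, let $\Sigma_I$ be the corresponding part of the front, and set
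$$\Theta(t)=\int_{\Sigma_I}|\nu-\bar\nu|^2dS.$$
Both $\int H(u(0))\,dx$ and $\|\chi(0)-{\bf 1}_{\{y<0\}}\|_1$ are at most $C\varepsilon^2$. By (\ref{eq:lyap}), $\Theta(t)\le C\varepsilon^2$, and $\Theta(t)\to0$ as $t\to+\infty$ if $T$ is infinite.

Let $\omega(y)$ be a cut-off that increases from $0$ to $1$ and then decreases to $0$. We have $\int_{\Sigma_I}\omega n_1\,dS=\int_I\!\int\omega'\chi\,dx\,dt\le1$. Since $1-n_1\le\frac12|\nu-\bar\nu|^2$, we deduce $S(\Sigma_I)\le1+\frac12\Theta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tang}
\int_I\!\int\left(|\partial_t\chi|+|\nabla'\chi|\right)\le C\sqrt{\Theta(1+\Theta)}\,.
\end{equation}
In particular $\chi(t)-{\bf 1}_{\{y<0\}}$ is integrable, locally uniformly in time. For $t\le1$ and $\varepsilon\le1$, its norm is at most $C\varepsilon$.

Suppose now that $t\ge1$ and $\Theta(t)\le\frac12$. Let $\hat\chi(y)$ be the average of $\chi$ over $I\times\T^{d-1}$. By (\ref{eq:tang}) and Poincar\'e's inequality,
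$$\|\chi(t)-\hat\chi\|_1\le C\sqrt\Theta\,.$$
The positive part of $\partial_y\chi$ is at most $(1-n_1)\,dS$, so that the positive variation of $\hat\chi$ does not exceed $\frac14$. Let $h$ be the essential supremum of the set $\{\hat\chi\ge\frac12\}$. Then $\hat\chi\ge\frac14$ for $y<h$, and $\hat\chi<\frac12$ for $y>h$. Since $\hat\chi-{\bf 1}_{\{y<0\}}$ is integrable, $h$ is finite. Almost everywhere, we have
$$|\hat\chi-{\bf 1}_{\{y<h\}}|\le3\min\{\hat\chi,1-\hat\chi\}\le3|\chi(t)-\hat\chi|.$$
Therefore $\|\chi(t)-{\bf 1}_{\{y<h\}}\|_1\le C\sqrt{\Theta(t)}$, which proves the second assertion. The first one follows too, because in the original variables
$$\|u(t)-\bar u(0,\cdot-he_1)\|_2^2\le C\int H(u(t))\,dx+C\|\chi(t)-{\bf 1}_{\{x_1<h\}}\|_1$$
for every $h\in\R$.
\enpr

\section{Proof of Theorem \protect\ref{th:curv}}\label{s:curv}

The Lagrangian is now arbitrary, and the observer depends on $(t,x)$. We normalize the conormals by
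$$\bar\nu=-Dy=(\partial_t\bar h,-1,\nabla'\bar h),\qquad\nu=(\partial_th,-1,\nabla'h),$$
so that $dS=dt\,dx'$ along $\Sigma$. We write $P=D\varphi$, $\chi={\bf 1}_{\{x_1<h\}}$ and $\bar\chi={\bf 1}_{\{x_1<\bar h\}}$. All the constants depend only on $L$ and on the reference solution.

\subsection{Choice of the multipliers}

\begin{lemma}\label{l:mult}
Let $(\bar P_a,\bar P_b,\bar\nu)$ be a stable shock, let $V$ be as in (\ref{eq:stab}), and write $g=g_{\bar P_b}$. For $\epsilon>0$ small, the vector $X=V+\epsilon g\bar\nu$ is timelike at $\bar P_b$, and
$$B_{\bar P_b}(X,\bar\nu;Y)\le-\frac{|Y|^2}C+C\left((V+g\bar\nu)\cdot Y\right)^2,\qquad\forall\,Y\in\R^{1+d}.$$
One may choose $\epsilon$ and $C$ uniformly over compact sets of stable shocks.
\end{lemma}

\bepr
The first assertion holds because the timelike cone is open. Since $V$ is timelike, $g$ is negative definite over the hyperplane $V\cdot Y=0$. Hence
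$$g(Y,Y)\le C(V\cdot Y)^2-\frac{|Y|^2}C\,.$$
Because $V\cdot\bar\nu=0$, we have $g(\bar\nu,\bar\nu)<0$, and in particular $V+g\bar\nu\ne0$. Over the hyperplane $(V+g\bar\nu)\cdot Y=0$, we compute
$$B_{\bar P_b}(X,\bar\nu;Y)=-(1-\epsilon)(V\cdot Y)^2+\frac\epsilon2\,|g(\bar\nu,\bar\nu)|\,g(Y,Y).$$
This is negative definite for $\epsilon$ small, which implies the stated inequality. Uniformity follows by compactness.
\enpr

Along the reference front, the lemma defines a Lipschitz field $X_*(t,x')$. Let $\zeta$ be a cut-off with values in $[0,1]$, equal to $1$ near the origin. With $e_0=(1,0)$, we set
$$X_b=\zeta(y)X_*+(1-\zeta(y))\,g_{\bar P_b}e_0,\qquad X_a=g_{\bar P_a}e_0.$$
The timelike cone is convex. Thus, if the support of $\zeta$ is small, these bounded Lipschitz fields are uniformly timelike at $\bar P_b$ and $\bar P_a$ respectively. We now define
$$Q_b=Q_{X_b,\bar P_b}(P),\qquad Q_a=Q_{X_a,\bar P_a}(P),\qquad Q=\chi Q_b+A(1-\chi)Q_a.$$
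For $\delta$ small, (\ref{eq:B}) and Proposition \ref{p:cur} show that $Q^0$ is comparable to $|Z|^2$, and that $|Q|\le CQ^0$.

\subsection{Away from the front}

We work on one side of $\Sigma$ and drop the index. Near a given point, $X$ is a combination, with positive Lipschitz coefficients, of $d+1$ constant vectors close to its value at this point. If $\delta$ is small, these vectors are timelike over the local range of $P$. Thus (\ref{eq:ent}) implies, with summation over repeated indices,
$$\Div E_X(P)\le(\partial_\alpha X^\beta)P_\beta J^\alpha(P)-L(P)\Div X.$$
We take the divergence of (\ref{eq:Qdec}). We use $\Div J(P)=0$ and the symmetry of $D\bar P$. The derivatives of $Z$ do not appear, because $Z$ is a gradient and $X\otimes\bar J-\bar J\otimes X$ is skew-symmetric. We obtain
\begin{align*}
\Div Q_{X,\bar P}(P)\le{}&(\partial_\alpha X^\beta)Z_\beta(J(P)-\bar J)^\alpha-L(P|\bar P)\Div X\\
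&-\left((X\cdot D)\bar P\right)\cdot\left(J(P)-\bar J-g_{\bar P}Z\right)-(X\cdot Z)\Div\bar J.
\end{align*}
The first three terms are $O(|Z|^2)$. The function $\Div\bar J$ is Lipschitz, and vanishes on the side of $\{y=0\}$ where $\bar P$ is a solution. It is thus $O(|y|)$ between the two fronts, and zero elsewhere. Notice that $|\chi-\bar\chi|\,|y|=(\chi-\bar\chi)y$. By Lemma \ref{l:div}, we conclude that
\begin{equation}\label{eq:int}
\Div Q\le C\left(|Z|^2+(\chi-\bar\chi)y\right)+[Q]\cdot\nu\,dS.
\end{equation}

\subsection{Along the front}

At almost every point of $\Sigma$, the traces $P_a,P_b$ satisfy (\ref{eq:RH}). We have $y=h-\bar h$ there. Let $Z_a,Z_b$ be the traces of $Z$. Let $Y_a,Y_b$ be the differences between $P_a,P_b$ and the reference states at the point $(t,\bar h(t,x'),x')$. Then
$$Y_a=Z_a+O(|y|),\qquad Y_b=Z_b+O(|y|).$$
Since $\nu$ is parallel to $[P]$, and $\nu_1=\bar\nu_1=-1$, we have
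\begin{equation}\label{eq:nu}
|\nu-\bar\nu|\le C(|Y_a|+|Y_b|).
\end{equation}
We expand the relation $[P]\cdot[J]=0$ about the reference shock, for which $[\bar P]=\bar\kappa\bar\nu$ and $[\bar J]=\bar\kappa V$, with $\bar\kappa$ bounded away from zero. This gives
$$|(V+g\bar\nu)\cdot Y_b|\le C(|Y_a|+|Y_b|^2).$$
On the other hand, (\ref{eq:B}) and (\ref{eq:nu}) yield
$$Q_b\cdot\nu\le B(X_*,\bar\nu;Y_b)+C\left(|y||Y_b|+y^2+\delta|Y_b|^2\right),$$
where $B$ is the form of Lemma \ref{l:mult}. We apply this lemma and Young's inequality. For $\delta$ small, we obtain
$$Q_b\cdot\nu\le-\frac{|Z_b|^2}C+C(|Z_a|^2+y^2).$$
Since $\bar\nu$ is uniformly timelike at $\bar P_a$, Proposition \ref{p:cur} also gives $Q_a\cdot\nu\ge|Z_a|^2/C$. Choosing $A$ large, we arrive at
\begin{equation}\label{eq:bdry}
[Q]\cdot\nu\le-\frac1C\left(|Z_a|^2+|Z_b|^2\right)+Cy^2.
\end{equation}

\subsection{End of the proof}

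It remains to control the displacement of the front. The field $\tau=(1,\partial_t\bar h\,e_1)$ satisfies $\Div\tau=0$ and $\tau\cdot Dy=0$. For $\lambda>0$, let
$$G=(\chi-\bar\chi)\left(y\tau+\lambda y^2(0,e_1)\right).$$
Then $G^0=(\chi-\bar\chi)y\ge0$, and $\int G^0dx=\frac12\|h-\bar h\|_2^2$. Because $y\,D\bar\chi=0$, we have
$$\Div G=\left(y\,\partial_t(h-\bar h)-\lambda y^2\right)dS+2\lambda G^0.$$
By (\ref{eq:nu}), $|\partial_t(h-\bar h)|\le C(|Z_a|+|Z_b|+|y|)$. Thanks to (\ref{eq:bdry}), we may fix $\lambda$ so large that
$$[Q]\cdot\nu+y\,\partial_t(h-\bar h)-\lambda y^2\le0.$$
With (\ref{eq:int}), the field $F=Q+G$ then satisfies $\Div F\le CF^0$ and $|F|\le CF^0$. The second part of Lemma \ref{l:div} gives Theorem \ref{th:curv}.
\enpr

\subsection{The case of gas dynamics}

\begin{prop}\label{p:gas}
Assume (\ref{eq:hyp}). Every compressive shock of (\ref{eq:pot}) is stable.

Let the reference solution of Theorem \ref{th:curv} be a flow with a compressive shock, and let $\delta$ be small. Let $u\in BV_{\rm loc}$ be a flow with compressive jumps. Assume that at almost every point, either $y>-\delta$ and $|P-\bar P_a|\le\delta$, or $y<\delta$ and $|P-\bar P_b|\le\delta$. Then $u$ is a solution with a front, to which Theorem \ref{th:curv} applies.
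\end{prop}

\bepr
The covector $\nu$ is timelike ahead, because $r_a>c(\rho_a)$. With the normalization of Paragraph \ref{ss:curve}, we have $V=\frac{\rho-1}m(1,sn)$. This vector is timelike behind, because $|sn-v_b|=r_b<c(\rho_b)$.

Let $\chi$ be the characteristic function of the set where the second alternative holds. It equals $1$ for $y<-\delta$ and $0$ for $y>\delta$. In the slab $|y|<2\delta$, the states $\bar P_a$ and $\bar P_b$ are far apart compared with $\delta$, so that $\chi$ is a Lipschitz function of $(t,x,P)$. Hence $\chi\in BV_{\rm loc}$.

At a jump of $\chi$, the conormal is parallel to $[P]$, thus its direction is close to $\pm\bar\nu$. Compressivity selects the sign $+$. Therefore $\chi$ is non-increasing along every direction of a fixed open cone around $(0,e_1)$. It follows that $\chi={\bf 1}_{\{x_1<h\}}$ almost everywhere, for a Lipschitz function $h$ with $|h-\bar h|\le\delta$.

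Being of class $BV_{\rm loc}$, $P$ has strong traces on both sides of this graph \cite{AFP}. Finally, (\ref{eq:ent}) follows from Proposition \ref{p:cur} and from (\ref{eq:sec}).
\enpr

\begin{thebibliography}{00}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara. {\em Functions of bounded variation and free discontinuity problems.} Oxford Univ. Press (2000).

\bibitem{CCVW1} G. Chen, J. Cheng, A. Vasseur, Y. Wang. Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations. arXiv:2610.10341 (2026).

\bibitem{CCVW2} G. Chen, J. Cheng, A. Vasseur, Y. Wang. Relative entropy and the inviscid limit for planar shocks of the multi-D Burgers' equation. arXiv:2610.19303 (2026).

\bibitem{CKV} G. Chen, S. Krupa, A. Vasseur. Uniqueness and weak-BV stability for $2\times2$ conservation laws. {\em Arch. Rat. Mech. Anal.}, {\bf246} (2022), pp 299--332.

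\bibitem{CF} G.-Q. Chen, M. Feldman. {\em The mathematics of shock reflection-diffraction and von Neumann's conjectures.} Annals of Math. Studies {\bf197}, Princeton Univ. Press (2018).

\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml. Global ill-posedness of the isentropic system of gas dynamics. {\em Comm. Pure Appl. Math.}, {\bf68} (2015), pp 1157--1190.

\bibitem{Daf} C. Dafermos. The second law of thermodynamics and stability. {\em Arch. Rat. Mech. Anal.}, {\bf70} (1979), pp 167--179.

\bibitem{DiP} R. J. DiPerna. Uniqueness of solutions to hyperbolic conservation laws. {\em Indiana Univ. Math. J.}, {\bf28} (1979), pp 137--188.

\bibitem{FK} E. Feireisl, O. Kreml. Uniqueness of rarefaction waves in multidimensional compressible Euler system. {\em J. Hyperbolic Differ. Equ.}, {\bf12} (2015), pp 489--499.

\bibitem{Gar} L. G{\aa}rding. Le probl\`eme de la d\'eriv\'ee oblique pour l'\'equation des ondes. {\em C. R. Acad. Sci. Paris, S\'er. A}, {\bf285} (1977), pp 773--775.

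\bibitem{KV} M.-J. Kang, A. Vasseur. Criteria on contractions for entropic discontinuities of systems of conservation laws. {\em Arch. Rat. Mech. Anal.}, {\bf222} (2016), pp 343--391.

\bibitem{Kru} S. Krupa. The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture. arXiv:2609.09353 (2026).

\bibitem{Leg} N. Leger. $L^2$ stability estimates for shock solutions of scalar conservation laws using the relative entropy method. {\em Arch. Rat. Mech. Anal.}, {\bf199} (2011), pp 761--778.

\bibitem{LV} N. Leger, A. Vasseur. Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations. {\em Arch. Rat. Mech. Anal.}, {\bf201} (2011), pp 271--302.

\bibitem{Maj} A. Majda. {\em The stability of multidimensional shock fronts}, and {\em The existence of multidimensional shock fronts.} Mem. Amer. Math. Soc., {\bf41} and {\bf43} (1983).

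\bibitem{MT} A. Majda, E. Thomann. Multi-dimensional shock fronts for second order wave equations. {\em Comm. Partial Diff. Equations}, {\bf12} (1987), pp 777--828.

\bibitem{MK} S. Markfelder, C. Klingenberg. The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock. {\em Arch. Rat. Mech. Anal.}, {\bf227} (2018), pp 967--994.

\bibitem{Rau} J. Rauch. BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one. {\em Comm. Math. Phys.}, {\bf106} (1986), pp 481--484.

\bibitem{Ser} D. Serre. $L^2$-type Lyapunov functions for hyperbolic scalar conservation laws. arXiv:2106.00337 (2021).

\bibitem{Tal} L. Talamini. Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems. arXiv:2606.23497 (2026).

\end{thebibliography}
\end{document}
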